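\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\tR}{\mathfrak t_{\R}}
\newcommand{\BZ}{\mathcal B}
\newcommand{\Sub}{\mathcal S}
\newcommand{\Ch}{X/\!\!/T}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[MV polytopes and totally nonnegative Chow quotient]{Mirkovi\'c--Vilonen polytopes and totally nonnegative Chow quotient of flag variety}
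\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{MV polytope, total positivity, Bruhat interval polytope, Chow quotient}
\subjclass[2020]{14M15, 14M25, 05E14, 17B10, 52B20}

\begin{abstract}
We prove that every Mirkovi\'c--Vilonen polytope, in any finite type, is subdivided into translated and scaled Bruhat interval polytopes, and that this subdivision is its farthest-point Delaunay subdivision. This answers a question of Boretsky, Dykes and Kamnitzer, who settled type A. We also prove that these subdivisions index the cells of the totally nonnegative part of the Chow quotient of the flag variety by a maximal torus, and that this space is homeomorphic, cell by cell, to a convex polytope.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complex semisimple algebraic group $G$ with maximal torus $T$ and Weyl group $W$. The Mirkovi\'c--Vilonen (MV) polytopes were introduced by Anderson \cite{And} as the moment polytopes of MV cycles in the affine Grassmannian. Kamnitzer \cite{Kam} characterized them by the tropical Pl\"ucker relations of Berenstein--Zelevinsky \cite{BZ}, and so identified them with the canonical basis. They also arise from modules over preprojective algebras \cite{BKT}. Kamnitzer observed that MV polygons of types $A_2$ and $B_2$ can be cut into quadrilaterals along simple root directions. Such cuts were later used to define affine MV polytopes in rank two \cite{BDKT}.

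Total positivity supplies a second family of polytopes. Lusztig's totally nonnegative part of the flag variety $X=G/B$ has cells indexed by the Bruhat intervals of $W$ \cite{Lus,Rie}, and the moment images of their closures are the Bruhat interval polytopes \cite{KW,TW}. When a torus orbit degenerates, its moment polytope breaks into pieces, and the Chow quotient \cite{Kap,KSZ91} is the space which records these degenerations. For the Grassmannian, Arkani-Hamed--Lam--Spradlin \cite{ALS} proved that the nonnegative part of the Chow quotient is homeomorphic to a polytope, whose faces correspond to the regular subdivisions of the hypersimplex into positroid polytopes.

The link between the two families was found in type A. Joswig--Loho--Luber--Olarte \cite{JLLO} and Boretsky--Eur--Williams \cite{BEW} showed that the positive tropical Pl\"ucker relations describe the regular subdivisions of the permutohedron into Bruhat interval polytopes. Boretsky--Dykes--Kamnitzer then asked whether all MV polytopes have subdivisions like those seen in rank two \cite[Question 1.1]{BDK}. Using \cite{BEW}, they subdivided each MV polytope of type A into translated and scaled Bruhat interval polytopes, indexed by what they call \emph{active intervals}. They left the other types open, pointing out that an extension of \cite{BEW} would be needed \cite[Section 1.4]{BDK}. In general type, particular subdivisions of the permutohedron into Bruhat interval polytopes were constructed by Knutson--Sanchez--Sherman-Bennett \cite{KSS}.

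We work in arbitrary finite type. By degenerating totally positive flags, we show that the fundamental weights can be minimized simultaneously against any solution of the tropical Pl\"ucker relations, and that the minimizers form a Bruhat interval (Proposition \ref{prop forward}). Geometrically, around any given center an MV polytope is inscribed in a Weyl polytope, which it touches at the vertices of a Bruhat interval (Theorem \ref{thm MV}). The vertices of a Weyl polytope lie on a sphere, so the points of contact are the points farthest from the center. This gives our first main theorem. Its terms are defined in Section \ref{sec MV}.

\begin{theorem}\label{thm main1}
Let $P$ be an MV polytope of any finite type. For any $W$-invariant inner product, the cells of the farthest-point Delaunay subdivision of $P$ are exactly the translated and scaled Bruhat interval polytopes
\[
\nu+\conv\{w\lambda\mid u\le w\le v\}
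\]
of the active intervals $[u,v]$ of $P$. Conversely, a GGMS polytope is an MV polytope if the Bruhat interval polytopes of its active intervals cover the permutohedron.
\end{theorem}

We then compare the Chow quotient $\Ch$ with a projective toric variety $Y$, obtained by expanding the Chow form of a torus orbit in a positive coordinate chart. The cones of the fan of $Y$ correspond to the subdivisions above (Proposition \ref{prop fan}), and the nonnegative parts of $Y$ and $\Ch$ are homeomorphic (Theorem \ref{thm homeo}). Our second main theorem follows.

\begin{theorem}\label{thm main2}
The totally nonnegative part $(\Ch)_{\ge0}$ is homeomorphic, as a stratified space, to a convex polytope of dimension $\dim X-\dim T$. Its strata correspond bijectively to the regular subdivisions of the permutohedron into Bruhat interval polytopes, and these are exactly the subdivisions formed by the active intervals of MV polytopes. In particular, $(\Ch)_{\ge0}$ is a regular CW complex and a closed ball.
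\end{theorem}

A few remarks are in order. To our knowledge, the Delaunay description in Theorem \ref{thm main1} and the homeomorphism in Theorem \ref{thm main2} are new even in type A. The idea of building a toric variety from a positive parametrization goes back to Postnikov--Speyer--Williams \cite{PSW}, and it was applied to Chow quotients in \cite{ALS}. Reading subdivisions off degenerating positive points is the method of \cite{ALS,BEW}, and reduction to two-dimensional faces appears in \cite{Kam,JLLO}. In rank two we use invariance of domain, so we never need the explicit Pl\"ucker relations of types $B_2$ and $G_2$. We do not address the interpretation of the subdivisions by preprojective or KLR modules, which is also asked for in \cite{BDK}.

Section \ref{sec notation} sets up notation. In Section \ref{sec BZ}, we attach a subdivision to each solution of the tropical Pl\"ucker relations and state the key claim (Theorem \ref{thm key}). Granting it, we prove Theorem \ref{thm main1} in Section \ref{sec MV}, construct $Y$ in Section \ref{sec toric}, and prove Theorem \ref{thm main2} in Section \ref{sec map}. The key claim is proved in Section \ref{sec key}. The Appendix contains an elementary lemma on functions on $W$.

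\section{Notation}\label{sec notation}

\subsection{Set up}
We take $G$ simply connected of rank $r$, with opposite Borel subgroups $B,B^-$ containing $T$ and with unipotent radicals $U,U^-$. The simple roots, simple reflections and fundamental weights are $\alpha_i$, $s_i$ and $\varpi_i$ for $i\in I$. We put $\rho=\sum_i\varpi_i$, and we write $N=\dim X$ for the length of the longest element $w_0$. The set of \emph{chamber weights} is
\[
\Gamma=\bigsqcup_{i\in I}W\varpi_i .
\]
A \emph{Bruhat interval} is a set $[u,v]=\{w\mid u\le w\le v\}$ with $u\le v$; in particular it is nonempty. A \emph{rank two coset} is a coset $wW_{ij}$, where $W_{ij}=\langle s_i,s_j\rangle$ and $i\ne j$.

Let $\tR$ be the real span of the coroots, with a $W$-invariant inner product. An element $\lambda\in\tR$ is \emph{antidominant} if $\langle\lambda,\alpha_i\rangle\le0$ for all $i$. Its Weyl polytope is then
\begin{equation}\label{eq Weyl}
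\conv(W\lambda)=\{x\in\tR\mid \langle x,w\varpi_i\rangle\ge\langle\lambda,\varpi_i\rangle\ \text{ for } w\in W,\ i\in I\}.
\end{equation}

\subsection{Regular subdivisions of the permutohedron}
The \emph{permutohedron} is $\Pi=\conv(W\rho)$. Its two-dimensional faces correspond to the rank two cosets. For $H\in\R^W$ and $\nu\in\tR$, let
\[
A_\nu(H)=\{w\in W\mid H(w)-\langle\nu,w\rho\rangle\text{ is minimal}\}.
\]
We call these sets the \emph{cells} of $H$. The polytopes $\conv(A_\nu(H)\rho)$ are the faces, of all dimensions, of the regular subdivision $S(H)$ of $\Pi$. For a regular subdivision $S$, the set
\[
C_S=\{H\in\R^W\mid S(H)=S\}
\]
is a relatively open rational polyhedral cone. These cones form the secondary fan, and $C_S\subseteq\overline{C_{S'}}$ if and only if $S'$ refines $S$ \cite[Chapter 7]{GKZ}. We denote by $\Sub$ the set of regular subdivisions all of whose cells are Bruhat intervals.

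Consider the linear map
\[
\eta\colon\R^\Gamma\to\R^W,\qquad M\mapsto H_M,\qquad H_M(w)=\sum_{i\in I}M_{w\varpi_i}.
\]
The following lemma is proved in the Appendix. For type A, compare \cite{JLLO}.

\begin{lemma}\label{lem eta}
The function $H_M$ is constant if and only if $M$ is constant on each orbit $W\varpi_i$. A function $H$ lies in the image of $\eta$ if and only if $\sum_{w\in D}(-1)^{\ell(w)}H(w)=0$ for every rank two coset $D$.
\end{lemma}

\section{Totally nonnegative flags and BZ data}\label{sec BZ}

\subsection{Flag minors and totally nonnegative cells}
Fix Chevalley generators $e_i,f_i$. Put $\dot s_i=\exp(-e_i)\exp(f_i)\exp(-e_i)$, and define $\dot w$ by means of a reduced word. Let $v_i$ be a highest weight vector of the fundamental representation $V_i$. For $\gamma=w\varpi_i$, the \emph{flag minor} $\Delta_\gamma(g)$ is the coefficient of $\dot wv_i$ in the weight decomposition of $gv_i$. We set $\Delta_w=\prod_i\Delta_{w\varpi_i}$ and, for $b\in X$,
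\[
W(b)=\{w\in W\mid\Delta_w(b)\ne0\}.
\]
This set is nonempty, because it contains $w$ when $b\in B\dot wB/B$. Hence we have morphisms
\begin{align*}
\pi_i&\colon X\to\PP(\C^{W\varpi_i}),\quad b\mapsto[\Delta_\gamma(b)]_{\gamma\in W\varpi_i},\\
\pi&\colon X\to\PP(\C^W),\qquad b\mapsto[\Delta_w(b)]_{w\in W}.
\end{align*}

Let $T_{>0}=\exp\tR$. Let $U^-_{>0}$ be the set of products $\exp(t_1f_{i_1})\cdots\exp(t_Nf_{i_N})$ with all $t_k>0$, where $(i_1,\dots,i_N)$ is a reduced word for $w_0$. Following Lusztig \cite{Lus}, we put $X_{>0}=U^-_{>0}B/B$ and let $X_{\ge0}$ be its closure. Both are stable under $T_{>0}$. The space $X_{\ge0}$ is the disjoint union of the nonempty cells \cite{Rie}
\[
R_{u,v}^{>0}=X_{\ge0}\cap (B^-\dot uB/B)\cap(B\dot vB/B)\qquad(u\le v).
\]

\begin{theorem}[{\cite[Section 7]{TW}; see also \cite{BH}}]\label{thm support}
If $b\in R_{u,v}^{>0}$, then $W(b)=[u,v]$.
\end{theorem}

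The next consequence is also in \cite{TW}.

\begin{lemma}\label{lem faces}
The vertices of any nonempty face of $\conv([u,v]\rho)$ are indexed by a Bruhat interval.
\end{lemma}

\begin{proof}
Take $b\in R^{>0}_{u,v}$ and $\nu\in\tR$, and let $b'\in X_{\ge0}$ be a limit point of $\exp(s\nu)b$ as $s\to\infty$. The element $\exp(s\nu)$ multiplies $\Delta_w$ by $e^{s\langle\nu,w\rho\rangle}$. Since $\pi$ is continuous, $W(b')$ consists of those $w\in[u,v]$ which maximize $\langle\nu,w\rho\rangle$. It is a Bruhat interval by Theorem \ref{thm support}.
\end{proof}

\subsection{BZ data}
The flag minors satisfy the subtraction-free Pl\"ucker relations of \cite{BZ}. Replacing $(+,\times)$ by $(\min,+)$ in them gives the \emph{tropical Pl\"ucker relations} on $M\in\R^\Gamma$; see \cite[Section 3]{Kam}. They come in groups, one for each rank two coset $wW_{ij}$, where $w$ is the shortest element of the coset. For example, if $s_is_j$ has order $3$, the group is the single relation
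\[
M_{ws_i\varpi_i}+M_{ws_j\varpi_j}=\min\bigl(M_{w\varpi_i}+M_{ws_is_j\varpi_j},\ M_{ws_js_i\varpi_i}+M_{w\varpi_j}\bigr).
\]
We denote the set of real solutions by $\BZ$ and call its elements \emph{BZ data}. No inequalities are imposed at this stage. We use two formal properties of the relations.
\begin{itemize}
\item[(R1)] The relations for $wW_{ij}$ say that $(M_{wu\varpi_i},M_{wu\varpi_j})_{u\in W_{ij}}$ is a BZ datum for the rank two group with Dynkin diagram $\{i,j\}$.
\item[(R2)] They are preserved by adding a constant to $M$ on any one orbit $W\varpi_i$.
\end{itemize}

Fix a reduced word $(i_1,\dots,i_N)$ for $w_0$, and let
\[
\Gamma_0=\{s_{i_1}\cdots s_{i_k}\varpi_i\mid 0\le k\le N,\ i\in I\}.
\]
This set has $N+r$ elements. Let $F$ be a nonzero Laurent polynomial in variables $z_\gamma$ $(\gamma\in\Gamma_0)$, and let $p\in\R^{\Gamma_0}$. We write $\trop F(p)$ for the minimum of $\langle\,\cdot\,,p\rangle$ on the Newton polytope $\Newt F$, and $\ini_pF$ for the sum of the terms attaining it. The function $\trop F$ is concave.

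Call $F$ \emph{positive} if it is a quotient of two nonzero polynomials with positive coefficients. Initial forms are multiplicative, so in this case $\ini_pF>0$ on $\R_{>0}^{\Gamma_0}$. Writing $e^{-q}=(e^{-q_\gamma})_\gamma$, we have
\begin{equation}\label{eq asymptotic}
F(e^{-q-sp})=e^{-s\trop F(p)}\bigl(\ini_pF(e^{-q})+o(1)\bigr)\qquad(s\to\infty).
\end{equation}

\begin{theorem}[Berenstein--Zelevinsky]\label{thm BZ}
The following hold.
\begin{itemize}
\item[(1)] The map $(\Delta_\gamma)_{\gamma\in\Gamma_0}\colon U^-_{>0}T_{>0}\to\R_{>0}^{\Gamma_0}$ is a homeomorphism.
\item[(2)] Every flag minor $\Delta_\gamma$ is a positive Laurent polynomial $F_\gamma$ in the minors indexed by $\Gamma_0$.
\item[(3)] The restriction map $\BZ\to\R^{\Gamma_0}$ is a bijection, with inverse $p\mapsto M(p)=(\trop F_\gamma(p))_{\gamma\in\Gamma}$.
\end{itemize}
\end{theorem}

This is contained in \cite[Sections 1 and 4]{BZ}, up to transposition and scaling by $T$; see also \cite[Section 4]{Kam}. In (2), the Laurent property holds because the twist map is biregular and the Chamber Ansatz is an invertible monomial change of variables. Positivity is obtained by iterating the Pl\"ucker relations.

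For $q\in\R^{\Gamma_0}$, we write $g(q)\in U^-_{>0}T_{>0}$ for the element with $\Delta_\gamma(g(q))=e^{-q_\gamma}$ for all $\gamma\in\Gamma_0$.

\subsection{The subdivision of a BZ datum}

\begin{proposition}\label{prop forward}
Let $M\in\BZ$ and $\nu\in\tR$, and put $c_i=\min_{\gamma\in W\varpi_i}(M_\gamma-\langle\nu,\gamma\rangle)$. Then
\[
A_\nu(H_M)=\{w\in W\mid M_{w\varpi_i}-\langle\nu,w\varpi_i\rangle=c_i\text{ for all }i\in I\},
\]
and this set is a Bruhat interval.
\end{proposition}

\begin{proof}
Let $A$ be the right hand side, and write $M=M(p)$. By \eqref{eq asymptotic}, there are constants $k_\gamma>0$ such that
\[
\Delta_\gamma\bigl(\exp(s\nu)g(sp)\bigr)=e^{-s(M_\gamma-\langle\nu,\gamma\rangle)}(k_\gamma+o(1))\qquad(\gamma\in\Gamma).
\]
Let $b\in X_{\ge0}$ be a limit point of the flags $\exp(s\nu)g(sp)B$ as $s\to\infty$. By continuity of $\pi_i$, for $\gamma\in W\varpi_i$ we have $\Delta_\gamma(b)\ne0$ if and only if $M_\gamma-\langle\nu,\gamma\rangle=c_i$. Thus $A=W(b)$, which is a Bruhat interval by Theorem \ref{thm support}. Finally, $H_M(w)-\langle\nu,w\rho\rangle\ge\sum_ic_i$ for all $w$, with equality exactly on the nonempty set $A$. Hence $A=A_\nu(H_M)$.
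\end{proof}

\subsection{The key claim}
Both main theorems need a converse, whose type A case is due to \cite{JLLO,BEW}. We postpone its proof to Section \ref{sec key}.

\begin{theorem}\label{thm key}
For $H\in\R^W$, the following are equivalent.
\begin{itemize}
\item[(a)] $H=H_M$ for some $M\in\BZ$.
\item[(b)] $S(H)\in\Sub$.
\item[(c)] Whenever a cell $\{w,w'\}$ of $H$ with two elements lies in a rank two coset, we have $|\ell(w)-\ell(w')|=1$.
\end{itemize}
When these conditions hold, every $M\in\R^\Gamma$ with $H_M=H$ belongs to $\BZ$.
\end{theorem}

\section{Subdivisions of MV polytopes}\label{sec MV}

\subsection{MV polytopes and active intervals}
For $M\in\R^\Gamma$, define $\mu_w\in\tR$ by $\langle\mu_w,w\varpi_i\rangle=M_{w\varpi_i}$ $(i\in I)$, and put
\[
P=\{x\in\tR\mid\langle x,\gamma\rangle\ge M_\gamma\text{ for all }\gamma\in\Gamma\}.
\]
If every $\mu_w$ lies in $P$, then $P$ is called the \emph{GGMS polytope} with datum $M$. In this case the $\mu_w$ are the vertices of $P$, possibly with repetitions, and $M_\gamma$ is the minimum of $\gamma$ on $P$ \cite[Section 2]{Kam}. It is an \emph{MV polytope} if moreover $M\in\BZ$. We allow real data. The moment polytopes of MV cycles are the MV polytopes with integral data \cite{Kam}.

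\begin{definition}[{\cite[Definition 2.2]{BDK}}]
A Bruhat interval $A$ is \emph{active} in $P$ if there are $\lambda,\nu\in\tR$ such that
\[
\mu_w=w\lambda+\nu\quad(w\in A),\qquad \langle\mu_w-w\lambda-\nu,w\rho\rangle>0\quad(w\notin A).
\]
Its polytope is $P_A=\conv\{\mu_w\mid w\in A\}=\nu+\conv(A\lambda)$.
\end{definition}

We have $\langle\mu_w-w\lambda-\nu,w\rho\rangle=H_M(w)-\langle\nu,w\rho\rangle-\langle\lambda,\rho\rangle$. Therefore
\begin{equation}\label{eq active}
\text{an interval which is active for $(\lambda,\nu)$ equals the cell $A_\nu(H_M)$.}
\end{equation}

The \emph{farthest-point Delaunay subdivision} of $P$ is the regular subdivision obtained by giving each vertex $x$ the height $-|x|^2$. Its cells are the convex hulls of the sets of vertices farthest from $\nu$, as $\nu$ runs over $\tR$.

\subsection{Proof of Theorem \ref{thm main1}}
We prove a more precise statement.

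\begin{theorem}\label{thm MV}
For a GGMS polytope $P$ with datum $M$, the following are equivalent.
\begin{itemize}
\item[(1)] $P$ is an MV polytope.
\item[(2)] For every $\nu\in\tR$ there is an antidominant $\lambda$ such that $P\subseteq\nu+\conv(W\lambda)$ and $\{w\in W\mid\nu+w\lambda\in P\}$ is a Bruhat interval.
\item[(3)] The polytopes $\conv(A\rho)$, for $A$ active in $P$, cover $\Pi$.
\end{itemize}
When they hold, the active intervals are exactly the cells of $H_M$, and their polytopes $P_A$ are exactly the cells of the farthest-point Delaunay subdivision of $P$. If $P$ has $|W|$ vertices, then \textup{(1)--(3)} are also equivalent to
\begin{itemize}
\item[(4)] the polytopes $P_A$, for $A$ active in $P$, cover $P$.
\end{itemize}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). Let $c_i$ be as in Proposition \ref{prop forward}, put $A=A_\nu(H_M)$, and define $\lambda$ by $\langle\lambda,\varpi_i\rangle=c_i$. For $x\in P$, $w\in W$ and $i\in I$, we have
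\begin{equation}\label{eq inscribed}
\langle x-\nu,w\varpi_i\rangle\ge M_{w\varpi_i}-\langle\nu,w\varpi_i\rangle\ge\langle\lambda,\varpi_i\rangle .
\end{equation}
If $w\in A$, then $\mu_w=\nu+w\lambda$ by Proposition \ref{prop forward}, so $\nu+w\lambda\in P$. Apply \eqref{eq inscribed} to this point, with $ws_i$ in place of $w$. We get $\langle\lambda,s_i\varpi_i\rangle\ge\langle\lambda,\varpi_i\rangle$, so $\lambda$ is antidominant. Now \eqref{eq Weyl} and \eqref{eq inscribed} give $P\subseteq\nu+\conv(W\lambda)$.

Conversely, suppose that $\nu+w\lambda\in P$. For $x=\nu+w\lambda$ the two ends of \eqref{eq inscribed} agree for every $i$, so $w\in A$. Thus the set in (2) is $A$, which is a Bruhat interval.

(2)$\Rightarrow$(3). Given $\nu$, take $\lambda$ as in (2), and let $A$ be the resulting interval. Since $M_\gamma$ is the minimum of $\gamma$ on $P$, the inclusion in (2) gives
\[
\langle\mu_w-w\lambda-\nu,w\varpi_i\rangle\ge0\qquad(w\in W,\ i\in I).
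\]
If $w\in A$, then $\nu+w\lambda\in P$ gives the opposite inequalities, so $\mu_w=w\lambda+\nu$. If $w\notin A$, then $\mu_w\ne w\lambda+\nu$ because $\mu_w\in P$. One of the inequalities is then strict, and so is their sum over $i$. Hence $A$ is active, and $A=A_\nu(H_M)$ by \eqref{eq active}. So the active intervals are exactly the cells of $H_M$, and (3) follows.

(3)$\Rightarrow$(1). An interior point of a maximal cell of $S(H_M)$ lies in no other cell. By \eqref{eq active} and (3), every maximal cell is therefore a Bruhat interval. Lemma \ref{lem faces} gives $S(H_M)\in\Sub$, and so $M\in\BZ$ by Theorem \ref{thm key}.

Now assume (1)--(3), and take $\nu,\lambda,A$ as above. The polytope $\nu+\conv(W\lambda)$ lies in the ball of radius $|\lambda|$ about $\nu$, and it meets the boundary sphere only in $\nu+W\lambda$. Hence the points of $P$ farthest from $\nu$ are the points $\nu+w\lambda=\mu_w$ with $w\in A$. The Delaunay cell of $\nu$ is thus $P_A$. This proves the statement on Delaunay cells, and it implies (4).

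Finally, assume (4), and suppose that the $\mu_w$ are distinct. Let $D$ be a rank two coset. The face $\conv\{\mu_w\mid w\in D\}$ of $P$ and the face $\conv(D\rho)$ of $\Pi$ are convex polygons whose vertices are labelled in the same cyclic order. The subdivision of the second polygon by $S(H_M)$ therefore transfers to the first.

By (4), the first polygon is covered by the sets $\conv\{\mu_w\mid w\in A\cap D\}$ with $A$ active. By \eqref{eq active}, these are cells of the transferred subdivision, so every maximal cell is of this form. By Lemma \ref{lem faces}, all cells of $H_M$ contained in $D$ are Bruhat intervals. Thus condition (c) of Theorem \ref{thm key} holds, and $M\in\BZ$.
\end{proof}

\begin{corollary}\label{cor all occur}
Every $S\in\Sub$ is the set of active intervals of an MV polytope with integral datum.
\end{corollary}

\begin{proof}
The cone $C_S$ is rational, so Theorem \ref{thm key} gives an integral $M\in\BZ$ with $S(H_M)=S$. Let $\lambda$ be a regular antidominant element of the coroot lattice, and add $\langle\lambda,\varpi_i\rangle$ to $M$ on $W\varpi_i$. This preserves $\BZ$ and $S$, and it replaces $\mu_w$ by $\mu_w+w\lambda$. For $\gamma\in W\varpi_i$, it increases $\langle\mu_w,\gamma\rangle-M_\gamma$ by $\langle w\lambda,\gamma\rangle-\langle\lambda,\varpi_i\rangle$. This is positive unless $\gamma=w\varpi_i$, in which case $\langle\mu_w,\gamma\rangle=M_\gamma$ already. So a large multiple of $\lambda$ gives an MV polytope, and Theorem \ref{thm MV} applies.
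\end{proof}

\section{Toric variety associated to the Chow form}\label{sec toric}

\subsection{The Chow quotient}\label{subsec Chow}
Embed $X$ in $\PP(\bigotimes_iV_i)$. The $\Delta_w$ are linear forms on this space with no common zero on $X$. So $\pi$ is a linear projection from a center disjoint from $X$, and it is a finite $T$-equivariant morphism. Let $Z_0\subseteq\PP(\C^W)$ be the closure of the $T$-orbit of $[1:\dots:1]$, and let $d$ be its degree.

We denote by $\mathcal C$ the Chow variety of effective cycles of dimension $r$ and degree $d$ in $X$, with its compact classical topology. We denote by $\mathcal C'$ the Chow variety of such cycles in $\PP(\C^W)$. The pushforward
\[
\pi_*\colon\mathcal C\to\mathcal C'
\]
is continuous. It has finite fibers, because $\pi$ is finite.

Let $X^\circ=\{x\in X\mid W(x)=W\}$. This open set contains $X_{>0}$ by Theorem \ref{thm BZ}. For $x\in X^\circ$, put $Z(x)=\overline{Tx}$. The differences $\rho-s_i\rho=\alpha_i$ generate the root lattice, so the adjoint torus acts freely on the dense torus of $\PP(\C^W)$. Hence $\pi$ maps $Z(x)$ birationally onto the translate $\pi(x)\cdot Z_0$. In particular,
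\begin{equation}\label{eq push}
Z(x)\in\mathcal C\qquad\text{and}\qquad\pi_*Z(x)=\pi(x)\cdot Z_0 .
\end{equation}
The map $Z\colon X^\circ\to\mathcal C$ is continuous. Indeed, if $x_n\to x$ in $X^\circ$, then any limit of the cycles $Z(x_n)$ contains $Z(x)$ and has the same degree.

\begin{definition}
The \emph{Chow quotient} $\Ch$ is the closure of $Z(X^\circ)$ in $\mathcal C$. Its \emph{totally nonnegative part} $(\Ch)_{\ge0}$ is the closure of $Z(X_{>0})$.

Let $S$ be a regular subdivision of $\Pi$. The stratum $(\Ch)_{S;>0}$ consists of those cycles in $(\Ch)_{\ge0}$ for which the sets $W(x)$, with $x$ a general point of a component, are exactly the maximal cells of $S$.
\end{definition}

\subsection{The Chow form of a torus orbit}
Decompose the Chow form of $Z_0$ into nonzero weight components $R_\varphi$ for the torus $(\C^\times)^W$. Here $\varphi$ runs over a finite set $\Phi\subseteq\Z_{\ge0}^W$, and the Chow form of $a\cdot Z_0$ is $\sum_{\varphi\in\Phi}a^\varphi R_\varphi$. The $R_\varphi$ are linearly independent. We identify cycles with their Chow forms up to scalars.

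\begin{theorem}[{Kapranov--Sturmfels--Zelevinsky \cite{KSZ92}; \cite[Chapter 8]{GKZ}}]\label{thm KSZ}
The normal fan of $\conv\Phi$ is the secondary fan. Let $S$ be a regular subdivision, and let $\Phi_S\subseteq\Phi$ be the set on which any $H\in C_S$ attains its minimum. For $a\in(\C^\times)^W$, the form $\sum_{\varphi\in\Phi_S}a^\varphi R_\varphi$ is the Chow form of a cycle with one component for each maximal cell $A$ of $S$. A general point of that component has nonzero coordinates exactly on $A$.
\end{theorem}

In particular, $\Phi_S$ determines $S$, and
\begin{equation}\label{eq span}
\spn C_S=\{H\in\R^W\mid\langle\varphi,H\rangle\text{ is independent of }\varphi\in\Phi_S\}.
\end{equation}

\subsection{A polytope $Q$ and its normal fan}
For $\varphi\in\Phi$, consider the positive Laurent polynomial
\[
F^\varphi=\prod_{w\in W}\prod_{i\in I}F_{w\varpi_i}^{\,\varphi_w}.
\]
It satisfies $\trop F^\varphi(p)=\langle\varphi,H_{M(p)}\rangle$. By \eqref{eq push}, we have
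\begin{equation}\label{eq Chow form}
\pi_*Z(g(q)B)=\Bigl[\sum_{\varphi\in\Phi}F^\varphi(e^{-q})R_\varphi\Bigr].
\end{equation}

\begin{definition}
We let $Q$ be the convex hull of the union of the polytopes $\Newt F^\varphi$ $(\varphi\in\Phi)$.
\end{definition}

The support function of $Q$ is
\begin{equation}\label{eq support function}
h(p)=\min_{a\in Q}\langle a,p\rangle=\min_{\varphi\in\Phi}\langle\varphi,H_{M(p)}\rangle .
\end{equation}
For $S\in\Sub$, put $\BZ_S=\eta^{-1}(C_S)$, and let $\sigma_S\subseteq\R^{\Gamma_0}$ be the image of $\BZ_S$ under restriction to $\Gamma_0$.

\begin{proposition}\label{prop fan}
The sets $\sigma_S$ $(S\in\Sub)$ are the relatively open cones of the normal fan of $Q$, and they are pairwise distinct. We have $\sigma_S\subseteq\overline{\sigma_{S'}}$ if and only if $S'$ refines $S$. Moreover, $\dim Q=N-r$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm key}, each $C_S$ with $S\in\Sub$ lies in the image of $\eta$, and $\BZ$ is the disjoint union of the nonempty relatively open convex cones $\BZ_S$. Theorem \ref{thm BZ}(3) then shows that the $\sigma_S$ are relatively open convex cones which partition $\R^{\Gamma_0}$, and that $p\mapsto M(p)$ is linear on each of them.

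We use the following fact twice. A nonnegative concave function on a relatively open convex set vanishes identically if it vanishes at one point.

First, fix $S\in\Sub$. On $\sigma_S$, the minimum in \eqref{eq support function} is attained by any fixed $\varphi\in\Phi_S$, so $h$ is linear there. Apply the fact to $\langle a,\cdot\,\rangle-h$ for $a\in Q$. It shows that all points of $\sigma_S$ are minimized on the same face of $Q$. Thus $\sigma_S$ lies in a single relatively open normal cone.

Second, let $\tau$ be a relatively open normal cone, so that $h$ is linear on $\tau$. Apply the fact to $\trop F^\varphi-h$. It shows that the set of $\varphi$ attaining the minimum in \eqref{eq support function} is constant on $\tau$. By Theorem \ref{thm KSZ}, $S(H_{M(p)})$ is then constant on $\tau$. So $\tau$ lies in a single $\sigma_S$, and the two partitions agree.

The map $\eta$ is open onto its image, so $\BZ_S\subseteq\overline{\BZ_{S'}}$ if and only if $C_S\subseteq\overline{C_{S'}}$. Restriction is a homeomorphism from the closed set $\BZ$ onto $\R^{\Gamma_0}$, which gives the second assertion.

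The smallest cone belongs to the trivial subdivision $S_0$. By Lemma \ref{lem eta},
\begin{equation}\label{eq lineality}
\BZ_{S_0}=\{M\mid M_\gamma=c_i+\langle\nu,\gamma\rangle\ (\gamma\in W\varpi_i)\text{ for some }c\in\R^I,\ \nu\in\tR\}.
\end{equation}
This space has dimension $2r$, so $\dim Q=(N+r)-2r$.
\end{proof}

\subsection{Nonnegative part of $Y$}
Let $Y$ be the closure of the image of the monomial map $z\mapsto[z^a]_a$, where $a$ runs over the lattice points of $Q$. Let $Y_{\ge0}$ be the set of its points with nonnegative coordinates. Denote by $Q_S$ the face of $Q$ with normal cone $\sigma_S$. For $q\in\R^{\Gamma_0}$, define a point $y_S(q)\in Y_{\ge0}$ by
\[
y_S(q)_a=\begin{cases}e^{-\langle a,q\rangle}&(a\in Q_S),\\ 0&(a\notin Q_S).\end{cases}
\]
It depends only on $q$ modulo $\spn\sigma_S$. These points form a stratum $Y_{S;>0}\cong\R^{\Gamma_0}/\spn\sigma_S$, and the strata partition $Y_{\ge0}$. The moment map is a homeomorphism
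\begin{equation}\label{eq moment}
Y_{\ge0}\to Q
\end{equation}
which takes $Y_{S;>0}$ onto the relative interior of $Q_S$ \cite[Section 4.2]{Ful}. We write $Y_{>0}$ for the dense stratum $Y_{S_0;>0}$.

\section{The map $\Psi\colon Y_{\ge0}\to(\Ch)_{\ge0}$}\label{sec map}

By \eqref{eq lineality}, changing $q$ by an element of $\sigma_{S_0}$ multiplies $g(q)$ on the left and on the right by elements of $T_{>0}$. This does not change the cycle $Z(g(q)B)$. We therefore have a continuous map
\[
\Psi\colon Y_{>0}\to\mathcal C,\qquad y_{S_0}(q)\mapsto Z(g(q)B),
\]
whose image is $Z(X_{>0})$. We first extend $\pi_*\circ\Psi$ to the boundary, and then extend $\Psi$ itself.

\subsection{Extension of $\pi_*\circ\Psi$}

\begin{proposition}\label{prop f}
The map $\pi_*\circ\Psi$ extends to a continuous injection $f\colon Y_{\ge0}\to\mathcal C'$. For $y\in Y_{S;>0}$, the cycle $f(y)$ has the Chow form $\sum_{\varphi\in\Phi_S}a^\varphi R_\varphi$ for some $a\in\R_{>0}^W$.
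\end{proposition}

\begin{proof}
Write $F^\varphi=\sum_ac_{\varphi,a}z^a$, and consider the linear expression
\[
f(y)=\Bigl[\sum_{\varphi\in\Phi}\Bigl(\sum_ac_{\varphi,a}y_a\Bigr)R_\varphi\Bigr].
\]
Fix $S\in\Sub$ and $p\in\sigma_S$, and let $y=y_S(q)$. By \eqref{eq support function}, $\Newt F^\varphi$ meets $Q_S$ if and only if $\varphi\in\Phi_S$. In that case the inner sum is $\ini_pF^\varphi(e^{-q})$, and otherwise it is zero. Define $K(q)\in\R^\Gamma$ by
\[
K(q)_\gamma=-\log\ini_pF_\gamma(e^{-q}).
\]
This is well defined because $F_\gamma$ is positive. Since initial forms are multiplicative, we obtain
\begin{equation}\label{eq f}
f(y_S(q))=\Bigl[\sum_{\varphi\in\Phi_S}\exp\bigl(-\langle\varphi,H_{K(q)}\rangle\bigr)R_\varphi\Bigr].
\end{equation}
The sum is nonzero, so $f$ is defined and continuous on all of $Y_{\ge0}$. It takes values in $\mathcal C'$ by Theorem \ref{thm KSZ}, and it extends $\pi_*\circ\Psi$ by \eqref{eq Chow form}.

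It remains to prove injectivity. By \eqref{eq f}, the point $f(y)$ determines $\Phi_S$, and hence $S$. Suppose that $f(y_S(q))=f(y_S(q'))$. By \eqref{eq f} and \eqref{eq span},
\[
\eta\bigl(K(q)-K(q')\bigr)\in\spn C_S .
\]
Since $C_S$ lies in the image of $\eta$, we have $\eta^{-1}(\spn C_S)=\spn\BZ_S$. Thus $K(q)-K(q')\in\spn\BZ_S$. For $\gamma\in\Gamma_0$, we have $F_\gamma=z_\gamma$, and so $K(q)_\gamma=q_\gamma$. Restricting to $\Gamma_0$ therefore gives $q-q'\in\spn\sigma_S$, which means that $y_S(q)=y_S(q')$.
\end{proof}

\subsection{Extension of $\Psi$}

\begin{theorem}\label{thm homeo}
The map $\Psi$ extends to a homeomorphism $Y_{\ge0}\to(\Ch)_{\ge0}$. It takes $Y_{S;>0}$ onto $(\Ch)_{S;>0}$ for every $S\in\Sub$, and the strata with $S\notin\Sub$ are empty.
\end{theorem}

\begin{proof}
Let $y\in Y_{\ge0}$. By \eqref{eq moment}, $y$ has a decreasing basis of neighborhoods $O_n$ for which $O_n\cap Y_{>0}$ is nonempty and connected. The set
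\[
L(y)=\bigcap_n\overline{\Psi(O_n\cap Y_{>0})}\subseteq\mathcal C
\]
is a decreasing intersection of nonempty compact connected sets, so it is nonempty and connected. By continuity of $\pi_*$ and $f$, it lies in the finite set $\pi_*^{-1}(f(y))$. Hence $L(y)$ is a single point, which we call $\Psi(y)$.

The graph of the extended map is the closure of the graph of the original one. It is compact, so the extension is continuous. It is injective because $\pi_*\circ\Psi=f$ is injective. Its image is compact and contains $Z(X_{>0})$ as a dense subset, so it equals $(\Ch)_{\ge0}$. A continuous bijection between compact Hausdorff spaces is a homeomorphism.

Let $y\in Y_{S;>0}$. Since $\pi$ is finite, the images of the components of $\Psi(y)$ are exactly the components of $f(y)$. By Proposition \ref{prop f} and Theorem \ref{thm KSZ}, we have $\Psi(y)\in(\Ch)_{S;>0}$. The strata of $(\Ch)_{\ge0}$ are disjoint, so the remaining assertions follow.
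\end{proof}

Composing $\Psi^{-1}$ with \eqref{eq moment}, we obtain a homeomorphism $(\Ch)_{\ge0}\to Q$ which takes $(\Ch)_{S;>0}$ onto the relative interior of $Q_S$. By Proposition \ref{prop fan}, the closure of this stratum is the union of the strata of all refinements of $S$ in $\Sub$. Together with Theorem \ref{thm MV} and Corollary \ref{cor all occur}, this proves Theorem \ref{thm main2}, subject to the key claim.

\section{Proof of Theorem \ref{thm key}}\label{sec key}

The implication (a)$\Rightarrow$(b) is Proposition \ref{prop forward}. The implication (b)$\Rightarrow$(c) holds because a Bruhat interval with two elements is a cover relation. We prove (c)$\Rightarrow$(a), together with the last assertion, starting in rank two.

\subsection{Rank two}
Suppose that $I=\{1,2\}$, and let $m$ be the order of $s_1s_2$. For $0\le k\le m$, let $a_k=s_1s_2s_1\cdots$ and $b_k=s_2s_1s_2\cdots$ be the alternating words with $k$ letters. We identify $w$ with the vertex $w\rho$. In cyclic order, the vertices of $\Pi$ are
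\[
e,\ a_1,\ \dots,\ a_{m-1},\ w_0,\ b_{m-1},\ \dots,\ b_1 .
\]
The chords $a_kb_k$ $(1\le k\le m-1)$ cut $\Pi$ into two triangles and the quadrilaterals
\[
\Pi_k=\conv\{a_k,a_{k+1},b_{k+1},b_k\}\qquad(1\le k\le m-2).
\]
The diagonals of $\Pi_k$ cross at one point. Interpolate $H\in\R^W$ linearly along each diagonal, and let $\kappa_k(H)$ be the value at this point along $a_kb_{k+1}$ minus the value along $b_ka_{k+1}$. This is a linear combination of the values of $H$ at the four vertices of $\Pi_k$, with all four coefficients nonzero. Define a linear map $\Lambda\colon\R^W\to\R^{m+1}$ by
\[
\Lambda(H)=\bigl(H(e),H(a_1),H(b_1),\kappa_1(H),\dots,\kappa_{m-2}(H)\bigr).
\]
Let $\mathcal D\subseteq\R^W$ be the set of functions which satisfy (c).

\begin{lemma}\label{lem injective}
The map $\Lambda$ is injective on $\mathcal D$.
\end{lemma}

\begin{proof}
Let $H\in\mathcal D$, and let $\widehat H$ be the convex piecewise affine function on $\Pi$ whose graph is the lower hull of $H$. It agrees with $H$ at the vertices, and its maximal domains of affinity are the maximal cells of $S(H)$.

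By (c), each interior edge of $S(H)$ is a diagonal of some $\Pi_k$. The two diagonals of $\Pi_k$ cross, so at most one of them is an edge. If $a_kb_{k+1}$ is an edge, then $\kappa_k(H)<0$. If $b_ka_{k+1}$ is an edge, then $\kappa_k(H)>0$. If neither is, then $\kappa_k(H)=0$. No edge meets the interior of a chord $a_kb_k$, so near that interior $\widehat H$ agrees with a single affine function $l_k$.

We recover the $l_k$ from $\Lambda(H)$ by induction. The function $l_1$ is determined by $H(e)$, $H(a_1)$ and $H(b_1)$. Suppose that $l_k$ is known and $k\le m-2$. If $\kappa_k(H)\le0$, then $\widehat H=l_k$ on the triangle $a_kb_kb_{k+1}$. This gives $H(a_k)$, $H(b_k)$ and $H(b_{k+1})$, and then $\kappa_k(H)$ gives $H(a_{k+1})$. The function $l_{k+1}$ is the affine function which agrees with $H$ at $a_k$, $a_{k+1}$ and $b_{k+1}$. The case $\kappa_k(H)>0$ is symmetric. Finally, $H(w_0)=l_{m-1}(w_0)$. Thus $\Lambda(H)$ determines $H$.
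\end{proof}

\begin{proposition}\label{prop rank two}
In rank two, $\mathcal D=\eta(\BZ)$.
\end{proposition}

\begin{proof}
We already know that $\eta(\BZ)\subseteq\mathcal D$. Here $|\Gamma_0|=m+2$. Identify $\R^{m+1}$ with the hyperplane $p_{\varpi_1}=0$ in $\R^{\Gamma_0}$, and consider
\[
\psi\colon\R^{m+1}\to\R^{m+1},\qquad p\mapsto\Lambda(H_{M(p)}).
\]
This map is continuous, and $\psi(tp)=t\psi(p)$ for $t\ge0$. By Lemma \ref{lem eta}, an element of $\ker\eta$ which vanishes at $\varpi_1$ is zero. Hence $p\mapsto H_{M(p)}$ is injective on our hyperplane, and $\psi$ is injective by Lemma \ref{lem injective}.

By invariance of domain, the image of $\psi$ contains a neighborhood of $0$. It is a cone, so $\psi$ is surjective. Given $H\in\mathcal D$, we can therefore find $p$ with $\Lambda(H)=\Lambda(H_{M(p)})$. Lemma \ref{lem injective} then gives $H=H_{M(p)}$.
\end{proof}

\begin{remark}
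The proof shows that, in rank two, the signs of $\kappa_1,\dots,\kappa_{m-2}$ identify $\Sub$ with $\{-,0,+\}^{m-2}$. So $Q$ is combinatorially a segment in type $A_2$, a square in type $B_2$, and a four-dimensional cube in type $G_2$.
\end{remark}

\subsection{Arbitrary rank}
Let $H\in\R^W$ satisfy (c). Take a rank two coset $wW_{ij}$, with $w$ its shortest element. The face $\conv(wW_{ij}\rho)$ is affinely isomorphic to the permutohedron of the rank two group of type $\{i,j\}$, with the vertex $wu\rho$ corresponding to $u$. The restriction of $S(H)$ to this face is the regular subdivision induced by $u\mapsto H(wu)$. Since $\ell(wu)=\ell(w)+\ell(u)$, this function satisfies (c). By Proposition \ref{prop rank two}, there is a rank two BZ datum $M'$ such that
\begin{equation}\label{eq local}
H(wu)=M'_{u\varpi_i}+M'_{u\varpi_j}\qquad(u\in W_{ij}).
\end{equation}
In particular, the alternating sum of $H$ over the coset vanishes. This holds for every rank two coset, so $H$ lies in the image of $\eta$ by Lemma \ref{lem eta}.

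Let $M$ be any element of $\R^\Gamma$ with $H_M=H$. For $k\ne i,j$, the weight $wu\varpi_k$ is independent of $u\in W_{ij}$. Hence the function $u\mapsto M_{wu\varpi_i}+M_{wu\varpi_j}$ differs from \eqref{eq local} by a constant. By Lemma \ref{lem eta} in rank two, the collection $(M_{wu\varpi_i},M_{wu\varpi_j})_{u}$ differs from $M'$ by a constant on each of the two orbits. By (R2), it is a rank two BZ datum. Since the coset was arbitrary, (R1) gives $M\in\BZ$.

This completes the proof of Theorem \ref{thm key}, and with it the proofs of Theorems \ref{thm main1} and \ref{thm main2}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem eta}}
The stabilizer of $\varpi_i$ is generated by the $s_j$ with $j\ne i$. Hence
\[
H_M(ws_i)-H_M(w)=M_{ws_i\varpi_i}-M_{w\varpi_i}.
\]
If $H_M$ is constant, then the function $w\mapsto M_{w\varpi_i}$ is invariant under right multiplication by every simple reflection, so it is constant. The converse is clear. This proves the first assertion.

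On a rank two coset, each function $w\mapsto M_{w\varpi_k}$ is invariant under right multiplication by at least one of the two generators. Its alternating sum over the coset is therefore zero, and the same holds for $H_M$.

Conversely, suppose that all these alternating sums vanish for $H$. Fix $i\in I$. On the oriented edges of the Cayley graph of $W$, put
\[
\theta_i(w\to ws_j)=\begin{cases}H(ws_i)-H(w)&(j=i),\\ 0&(j\ne i).\end{cases}
\]
This changes sign when an edge is reversed. Consider the cycle formed by a coset $wW_{jk}$. The sum of $\theta_i$ around it is zero if $i\notin\{j,k\}$. Otherwise it is, up to sign, the alternating sum of $H$ over the coset, so it is again zero.

By the Coxeter presentation of $W$, these cycles generate all cycles of the graph. So there is a function $f_i$ on $W$ with $f_i(ws_j)-f_i(w)=\theta_i(w\to ws_j)$ for all $w$ and $j$. It is invariant under right multiplication by $s_j$ for $j\ne i$, so we may write $f_i(w)=M_{w\varpi_i}$. The function $H-\sum_if_i$ is constant. Adding this constant to one of the $f_i$ gives $H=H_M$. \qed

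\end{document}
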